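\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cal}{\mathcal}
\newcommand{\ind}[1]{\mathbf 1_{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\Span}{Span}

\title{Delocalization for quantum percolation on the hypercube\\ and other expanding graphs}
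\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of bond percolation on a deterministic regular graph, when the mean degree is large and the percolation probability is small. We prove a local semicircle law down to a scale determined only by the expansion of the underlying graph. It is uniform in the size of the graph and needs no assumption on short cycles. On the hypercube with $N$ vertices, most eigenvectors are spread over $N^{1-o(1)}$ vertices, however slowly the mean degree diverges. On expanders, even of bounded degree, most eigenvectors are spread over a positive fraction of the vertices. On Cayley graphs with spectral radius bounded away from one, we obtain absolutely continuous spectrum. In particular, every finitely generated nonamenable group has a Cayley graph on which quantum percolation has extended states. The proof transports a log-determinant of the imaginary part of the Green function along a critical branching random walk.
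\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\mathbb B$ be a $D$-regular graph, called the \emph{host graph}. Keep each of its edges independently with probability $p$, and let $A$ be the adjacency matrix of the resulting subgraph. We set
\begin{equation}\label{defH}
d:=pD\,,\qquad H:=\frac{A}{\sqrt{d(1-p)}}\,.
\end{equation}
The problem of \emph{quantum percolation} is to decide whether the eigenvectors of $H$ are localized or delocalized.

If $\mathbb B$ is the complete graph on $N$ vertices, we obtain the Erd\H{o}s--R\'enyi graph. Its eigenvectors are completely delocalized for $d\geq C\log N$ \cite{EKYY1,HKM}. Alt, Ducatez and Knowles \cite{ADK1} showed that at and below the critical scale $d\asymp\log N$ a delocalized phase persists in the bulk, down to $d\asymp\sqrt{\log N}$, and that it coexists with a semilocalized phase; see also \cite{ADK2}. Recently, Bourgade, Cipolloni, Henheik, Huang and Knowles \cite{BCHHK} proved an averaged local law at the optimal scale, delocalization of most eigenvectors, and bulk universality whenever $d\to\infty$.

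These proofs use that the neighbours of a vertex are a uniform sample of the whole graph, so that local averages of the Green function can be replaced with global ones. The self-consistent equation with local averages is unstable \cite[Section 2.3]{ADK1}, and on a general host graph it is the only one available. The hypercube is a natural test case. Its degree is $\log_2N$, so that percolation on it always lies at or below the critical scale. It is a classical host graph in combinatorics \cite{AKS}, and it is the configuration space on which many-body localization is phrased as a one-particle problem, following \cite{AGKL}.

In this paper we replace the mean-field structure with a weak form of expansion. Let $S$ be the transition matrix of the simple random walk on $\mathbb B$. For fixed $\rho<1$, let $r_\rho$ be the fraction of eigenvalues of $S$ outside $[-\rho,\rho]$. Thus $Nr_\rho$ is the \emph{threshold rank} of \cite{ABS}. We prove that the semicircle law holds at most vertices and most energies, down to spectral scales close to $r_\rho$. The lower bound on $d$ does not depend on $N$. Three cases are of particular interest.
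\begin{enumerate}[label=(\roman*)]
\item For the hypercube, $r_\rho\leq N^{-1+\eps}$ if $\rho$ is close to $1$.
\item For an expander, $r_\rho=1/N$.
\item For a nonamenable Cayley graph, $r_\rho=0$.
\end{enumerate}

Apart from the complete graph, delocalization for percolation has mainly been understood on trees and tree-like graphs. Absolutely continuous spectrum was proved for regular trees with $p$ near $1$ in \cite{Bor}, and for Galton--Watson trees of large mean degree in \cite{AB}, while it is absent near the classical threshold \cite{BO1}. For the passage from trees to finite tree-like graphs, see \cite{Bor,AS}. For general variance profiles, the local law of \cite{EKYY2} stops at the scale of the largest variance. Smaller scales have been reached for band matrices of polynomially growing width \cite{YY,DYYY}. For the Anderson model with weak diagonal disorder, there has been striking recent progress on $\mathbb Z^n$ \cite{OAI,YaYi} and on the hyperbolic square lattice \cite{BO2}. Our argument is of a different kind and does not use these results. To the best of our knowledge, no local law on exponentially small scales was known for the percolated hypercube, and no delocalization result was known for percolation on general expanders or nonamenable groups.

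\paragraph{Conventions.} We write $C$ and $c$ for positive constants, which may depend on $\rho$. We denote by $m$ the Stieltjes transform of the semicircle density $\varrho(E)=\frac1{2\pi}\sqrt{(4-E^2)_+}$, and by $G(z):=(H-z)^{-1}$ the Green function.

\subsection{Results -- finite graphs}
For an orthonormal eigenbasis $u_1,\dots,u_N$ of $H$, define
\[
h(s):=\frac1N\sum_{i}\sum_x u_i(x)^2\,\ind{u_i(x)^2>s}\,.
\]
This is the average mass that an eigenvector puts on entries whose square exceeds $s$. The following bounds hold for every choice of eigenbasis.

\begin{theorem}[Hypercube]\label{thm:cube}
For any $\eps>0$ there is a constant $\cal C$ such that the following holds. If $\mathbb B=\{0,1\}^n$, $N=2^n$, and $\cal C/n\leq p\leq1/\cal C$, then $\E\, h(N^{-1+\eps})\leq\eps$.
\end{theorem}

Suppose that $p\to0$ and $pn\to\infty$, at arbitrary rates. Then, with high probability, for all but $o(N)$ eigenvectors, any set carrying a fixed positive part of the mass has $N^{1-o(1)}$ vertices. Recall that the classical percolation threshold of the hypercube is $1/n$.

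\begin{theorem}[Expanders]\label{thm:exp}
For any $\eps>0$ and $\rho<1$ there is a constant $\cal C$ such that the following holds. If all eigenvalues of $S$ but one lie in $[-\rho,\rho]$ and $\cal C/D\leq p\leq1/\cal C$, then $\E\, h(\cal C/N)\leq\eps$.
\end{theorem}

For the complete graph and $d\to\infty$, this estimate is due to \cite{BCHHK}. In Theorem \ref{thm:exp} the host graph is any expander, and both $D$ and $d$ may stay bounded.

\subsection{Results -- infinite graphs}
\begin{theorem}[Nonamenable groups]\label{thm:group}
For any $\eps>0$ and $\rho<1$ there is a constant $\cal C$ such that the following holds. Let $\mathbb B$ be a Cayley graph with $\norm S\leq\rho$, and let $\cal C/D\leq p\leq1/\cal C$. Denote by $f$ the density of the absolutely continuous part of the spectral measure of $H$ at the identity. Then
\[
\E\int_\R|f(E)-\varrho(E)|\,\dd E\leq\eps\,.
\]
In particular, for $\eps<1$ the operator $H$ almost surely has absolutely continuous spectrum.
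\end{theorem}

Every finitely generated nonamenable group has Cayley graphs of arbitrarily small spectral radius \cite{Thom}. Their degrees are large, since $\norm S\geq D^{-1/2}$. Hence Theorem \ref{thm:group} applies to every such group, with $p$ within a constant factor of the classical threshold, which is at least $1/D$.

\subsection{Extension to general random matrices}
All three theorems follow from one local law.

\begin{definition}\label{def:ens}
Let $V$ be a finite set or a countable group. A \emph{$\delta$-ensemble} is a real symmetric matrix $H=(H_{xy})_{x,y\in V}$ with zero diagonal and independent entries up to symmetry, whose variances $S_{xy}:=\operatorname{Var}H_{xy}$ and means satisfy
\[
\sum_yS_{xy}=1\,,\qquad|H_{xy}-\E H_{xy}|\leq\delta\,,\qquad\sum_y(\E H_{xy})^2\leq\delta^2\,.
\]
We assume that each row of $S$ has finite support and that $H_{xy}=0$ when $S_{xy}=0$. If $V$ is finite, the \emph{root} $o$ is an independent uniform vertex. If $V$ is infinite, $o$ is the identity and the law of $H$ is assumed to be invariant under left translations. We set $r_\rho:=\E\,(\ind{\R\setminus[-\rho,\rho]}(S))_{oo}$.
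\end{definition}

\begin{theorem}[Local law]\label{thm:ll}
For any $\eps>0$ and $\rho<1$ there is $\delta>0$ such that the following holds. Let $H$ be a $\delta$-ensemble and $0<\eta\leq1$. Suppose that either
\begin{enumerate}[label=(\roman*)]
\item $r_\rho\leq\eta^{1+\eps}$, or
\item $|V|=N$, $r_\rho=1/N$, and $N\eta\geq1/\delta$.
\end{enumerate}
Then
\begin{equation}\label{ll}
\E\int_\R\bigl|\im G_{oo}(E+\ii\eta)-\im m(E+\ii\eta)\bigr|\,\dd E\leq\eps\,.
\end{equation}
\end{theorem}

For $\cal C/D\leq p\leq1/\cal C$ and $\cal C\geq2$, the matrix \eqref{defH} is a $\sqrt{2/\cal C}$-ensemble. If the edges carry independent random signs, the mean vanishes. In that case, with the normalization $A/\sqrt d$, Theorems \ref{thm:cube}--\ref{thm:group} hold for all $\cal C/D\leq p\leq1$.

\subsection{The limits of the results}
The scale $r_\rho$ cannot be improved in general. For a disjoint union of complete graphs of size $s$ we have $r_\rho=1/s$, and each spectral measure has at most $s$ atoms.

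The average over eigenvectors cannot be removed either, since for bounded $d$ a positive fraction of the vertices is isolated. Accordingly, we do not prove $\ell^\infty$-bounds, and we do not claim that the spectrum in Theorem \ref{thm:group} is purely absolutely continuous.

We do not treat unsigned percolation with $p$ of order one, where the mean of $H$ affects the limiting density. For $\mathbb B=\mathbb Z^n$ we have $r_\rho\leq2\ee^{-c(\rho)n}$ with $c(\rho)\to\infty$ as $\rho\to1$. In high dimensions we therefore get the local law down to $\eta=\ee^{-Kn}$ for any fixed $K$, but no information on the spectral type.

\section{Basic definitions and overview of proof}

\subsection{Basic definitions}
We fix $\rho$ and consider a sequence of ensembles with $\delta\to0$. Limits and the symbol $o(1)$ refer to this sequence. The parameters $M,k,L,\ell,n,\theta,\gamma,R$ are always fixed \emph{before} the limit is taken. An event holds \emph{up to probability $q$} if its complement has probability at most $Cq+o(1)$. We write $[x]_R:=(x\wedge R)\vee(-R)$ and $S(x,B):=\sum_{y\in B}S_{xy}$.

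A \emph{sample} is a finite rooted tree placed in $V$ as follows, independently of everything else. The root is placed at $o$, and each child of a node at $x$ is placed independently according to $S(x,\cdot)$. Since $S_{xy}\leq\delta^2$, distinct nodes lie at distinct vertices with probability $1-o(1)$. We ignore the complementary event and identify nodes with vertices.

Let $o=x_0,x_1,\dots$ be the random walk with transition matrix $S$. As $S$ is symmetric, any path of length $j$ in a sample has, jointly with $H$, the law of $(x_0,\dots,x_j)$, up to a translation if $V$ is infinite. We call this fact \emph{stationarity}. It includes the reversal of paths.

For finite $U\subset V$, let $H^{(U)}$ be $H$ with the rows and columns in $U$ removed, and let $G^{(U)}$ be its Green function, extended by zero. Our main objects are the vectors
\[
a_x^U:=\sqrt{\im z}\,G^{(U)}(z)\mathbf 1_x\in\ell^2(V)\,,\qquad a_x:=a_x^{\emptyset}\,.
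\]
By the Ward identity, $\scal{a_x^U}{a_y^U}=\im G^{(U)}_{xy}$, which is real. We write $K:=\im G$. For a finite set $W$, we regard $a^U_W=(a^U_w)_{w\in W}$ as an operator $\mathbb C^W\to\ell^2(V)$, and we write $G_W^{(U)}$ and $K_W$ for $W\times W$ submatrices. Singular values are denoted by $s_1\geq s_2\geq\cdots\geq s_{\min}$.

Let $W\cap U=\emptyset$. Restricting the equation for $G^{(U)}\mathbf 1_x$ to the complement of $U\cup W$ gives
\begin{equation}\label{schur}
a_x^U=a_x^{U\cup W}-\sum_{w\in W}G^{(U)}_{wx}\,\xi_w\,,\qquad\xi_w:=\sum_yH_{wy}\,a_y^{U\cup W}-\sqrt{\im z}\,\mathbf 1_w\,.
\end{equation}
For fixed $z$, the vectors $\xi_w$, $w\in W$, are independent given $H^{(U\cup W)}$. From \eqref{schur} we get
\begin{equation}\label{schur2}
a_W^U=-\xi_W\,G_W^{(U)}\,,\qquad a_x^{U\cup W}=a_x^U-a_W^U\,(G_W^{(U)})^{-1}G^{(U)}_{Wx}\,.
\end{equation}

\subsection{Overview of proof}
The matrix $(K_{xy}^2)$ is positive semidefinite, and its row sums are controlled by the Ward identity. A trace inequality then shows that $a_x$ and $a_y$ are nearly orthogonal when $x$ and $y$ are many steps apart (Lemma \ref{lem:dec}). This is how expansion enters. The difficulty is to bring this information from distance $k$ back to distance one. Losing a constant factor per step is easy, but it is not affordable when $\rho$ is close to $1$.

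We measure the information by $\log\det K_W$, where $W$ consists of $M$ random neighbours of $o$. By \eqref{schur}, replacing $a_w$ with $\xi_w$ changes this quantity by exactly $\log|G_{ww}|^2$. This is harmonic in $z$, and its average over the bulk is $\log|m|^2=0$.

Next, $\xi_w$ is a random combination of the vectors at the neighbours of $w$. Replacing it with a single one of them would lose a constant. Instead, we replace it with $L$ of them with probability $1/L$, and with none otherwise. The loss is then only $O(\log L/L)$ (Lemma \ref{lem:ent}). Iterating produces a critical branching random walk. After $k\asymp\log M$ generations its families are nearly orthogonal, and we obtain $\log\det(K_W/K_{oo})\geq-o(M\log M)$.

Thus the vectors at the neighbours of $o$ cannot be approximated by $M$-dimensional subspaces with an error polynomially small in $M$ (Proposition \ref{prop:tail}). This forces the off-diagonal entries of $G$ to vanish. The equality case of Jensen's inequality then identifies the diagonal entries. All of these steps are invariant under a rescaling of $K$, so that no a priori bound on $G$ has to be propagated.

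Several ingredients have precedents. The combination of harmonicity with the equality case of Jensen's inequality goes back to Kotani \cite{Kot} and, on trees, to Aizenman, Sims and Warzel \cite{ASW}. The restriction of the Green function to sampled vertices is used for the complete graph in \cite{BCHHK}. The Gaussian determinant estimate in Lemma \ref{lem:ent} is in the spirit of \cite{Bar}. Lemma \ref{lem:harnack}(ii) uses the forward-backward martingale decomposition of \cite{LZ,NPSS}.

\subsection{The random spectral parameter}
The results of this and the next subsection are proved in Appendix \ref{app}. We start with the global law.

\begin{lemma}\label{lem:global}
For fixed $j$, we have $\E|G^{(U)}_{xx}(\zeta)-m(\zeta)|\to0$ uniformly in $|U|\leq j$, $x\notin U$, and $\zeta$ in compact subsets of the upper half-plane.
\end{lemma}

Suppose that $\eta\to0$. Let $E_0$ be uniform on $[-2,2]$ and put $z_0:=E_0+\ii\alpha$. Here $\alpha\geq2\eta$ tends to zero so slowly that Lemma \ref{lem:global} holds at $z_0$ for every fixed $j$. Let $(z_t)$ be a planar Brownian motion started at $z_0$.

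\begin{definition}
A spectral parameter $z=z_\tau$ is \emph{admissible} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\tau$ is a stopping time for the filtration generated by $H$, $(z_t)$, and possibly an independent auxiliary variable. Moreover, $\im z_t\geq\eta/2$ for $t\leq\tau$.
\item For each finite $U$ there is a variable $z^U$, depending on $H$ only through $H^{(U)}$, such that $\P(z\neq z^U)\to0$ uniformly over $U$ of bounded size.
\end{enumerate}
\end{definition}

Except in the proof of Theorem \ref{thm:ll}(ii), $\tau$ is simply the hitting time of the line $\R+\ii\eta$. This is the only choice we allow for infinite $V$. By (b), we may treat $z$ as independent of any bounded number of rows of $H$, at the cost of an error $o(1)$ in probability. We do so without further mention. Note that $z-E_0\to0$ in probability.

\begin{lemma}\label{lem:z}
Let $z$ be admissible.
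\begin{enumerate}[label=(\roman*)]
\item For any $U,W$ and $u\geq1$, each entry of $G^{(U)}$ and of $(G_W^{(U)})^{-1}$ exceeds $u$ in absolute value with probability at most $C/u$.
\item The variables $f_x^U:=\log G_{xx}^{(U)}(z)-\log m(z)$ have uniformly exponential tails. If $F$ is a fixed polynomial without constant term in such variables, with $x$ and $U$ taken from a sample, then $\E F\to0$. Moreover, $\E\log|G^{(U)}_{xx}|\to0$.
\end{enumerate}
\end{lemma}

\subsection{Random sums of vectors}\label{sec:sums}
Let $(h_y)$ be finitely many independent real variables with $|h_y-\E h_y|\leq\delta$, whose variances $s_y$ sum to one. Let $b$ and $b_y$ be deterministic vectors in a Hilbert space, and set
\[
\xi:=b+\sum_yh_yb_y\,,\qquad q_\theta:=\max\{q\geq0:s(\{y:\norm{b_y}\geq q\})\geq\theta\}\,.
\]
Let $y_1,y_2,\dots$ be independent indices with law $s$. All estimates below are uniform in these data.

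\begin{lemma}[Anticoncentration]\label{lem:anti}
For $\lambda,u>0$ and $0<\theta\leq1$ we have
\[
\P(\norm\xi<\lambda q_\theta)\leq C(\lambda+\delta)/\sqrt\theta\,,\qquad\P(\norm{b_{y_1}}>u\norm\xi)\leq C(1/u+\delta)^{2/3}\,.
\]
\end{lemma}

\begin{lemma}[One-step entropy inequality]\label{lem:ent}
Suppose that all $\scal{b_y}{b_{y'}}$ are real and that $\xi\neq0$ almost surely. Put $X:=\log\norm\xi^2$ and $X':=\frac1L\log\det\Gram(b_{y_1},\dots,b_{y_L})$. Then for $L\geq2$ and $R\geq1$,
\[
\E[X-X']_R\geq-C\Bigl(\frac{\log L}{L}+\ee^{-R}\Bigr)-o(1)\,.
\]
\end{lemma}

\begin{lemma}[Dual vector]\label{lem:dual}
Let $\ell$ be large and $0<\theta<1$. Let $t$ be the infimum of $\sum_{y\notin B}s_y\dist(b_y,\cal V)^2$ over sets $B$ with $s(B)\leq\theta$ and subspaces $\cal V$ with $\dim\cal V\leq\ell$. There is a random vector $\zeta$, depending only on those $h_y$ with $b_y\neq0$, such that $\E|\scal\zeta v|^2\leq\norm v^2/\ell$ for all deterministic $v$, and such that, up to probability $\ell^{-1/2}$,
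\[
\norm\zeta\leq1+\ell^{-1/4}\,,\qquad|\scal\zeta\xi|\geq\sqrt t-C\ell^{-1/4}\norm\xi\,.
\]
On this event, $\norm\xi^2\geq(1-C\ell^{-1/4})\,t$.
\end{lemma}

A first consequence of Lemma \ref{lem:anti} is that $\norm{a_x}$ varies slowly along the random walk.

\begin{lemma}\label{lem:harnack}
Let $z$ be admissible and $u\geq1$.
\begin{enumerate}[label=(\roman*)]
\item Up to probability $u^{-1/3}$, we have $1/u\leq\norm{a_{x_1}}/\norm{a_o}\leq u$.
\item For any $\nu\geq2$, we have $\P\bigl(\bigl|\log(\norm{a_{x_j}}/\norm{a_o})\bigr|>u\bigr)\leq C_\nu(\sqrt j/u)^\nu+o(1)$.
\end{enumerate}
\end{lemma}

\section{Proof of the main results}

We say that $z$ is \emph{decorrelating} if it is admissible and, for every fixed $j\geq1$,
\begin{equation}\label{dec}
\E\,\frac{K_{x_0x_j}^2}{K_{x_0x_0}K_{x_jx_j}}\leq\rho^j+o(1)\,.
\end{equation}
The core of the paper is the following result, proved in Sections \ref{sec:diag} and \ref{sec:transport}.

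\begin{proposition}\label{prop:main}
If $z$ is decorrelating, then $G_{oo}(z)-m(z)\to0$ in probability.
\end{proposition}

\begin{lemma}\label{lem:dec}
Let $z$ be admissible. Suppose that there is a deterministic $\kappa>0$ with $\P(K_{oo}\geq\kappa)\to1$ and $r_\rho/(\eta\kappa)\to0$. Then $z$ is decorrelating.
\end{lemma}

\begin{proof}
Put $X_{xy}:=K_{xy}^2/(K_{xx}K_{yy})$ if $K_{xx},K_{yy}\geq\kappa$, and $X_{xy}:=0$ otherwise. By the Schur product theorem, $X\geq0$. Since $K^2\leq K/\im z$, the row sums of $X$ are at most $2/(\eta\kappa)$, and hence so is $\norm X$.

The functional $Y\mapsto\E Y_{oo}$ is a trace on deterministic matrices, which we take to be translation invariant if $V$ is infinite. We apply it to $S^j\,\E X$. From $S^j\leq\rho^j+\ind{|S|>\rho}$ we get $\E X_{x_0x_j}\leq\rho^j+2r_\rho/(\eta\kappa)$. The truncation changes the left-hand side of \eqref{dec} by $o(1)$.
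\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ll}]
It suffices to show that the left-hand side of \eqref{ll} tends to zero along any sequence with $\delta\to0$ that satisfies (i) or (ii). Both $\im G_{oo}$ and $\im m$ have integral $\pi$. It is therefore enough to prove
\begin{equation}\label{ll2}
\E\int_\R(\im m-\im G_{oo})_+(E+\ii\eta)\,\dd E\to0\,.
\end{equation}
If $\eta$ is bounded below, this follows from Lemma \ref{lem:global}. We may thus assume that $\eta\to0$. Let $\sigma$ be the hitting time of $\R+\ii\eta$. The law of $\re z_\sigma$ tends to that of $E_0$ in total variation. Hence \eqref{ll2} follows from
\begin{equation}\label{ll3}
\E(\im m-\im G_{oo})_+(z_\sigma)\to0\,.
\end{equation}

\emph{Case (i).} Say that $a\in[0,1)$ is attainable if \eqref{ll2} holds for all sequences with $r_\rho^a\leq\eta\leq1$. The value $a=0$, which means $\eta=1$, is attainable.

Let $a$ be attainable, let $a<a'<(1+a)/2$, and suppose that $\eta\geq r_\rho^{a'}$ and $\eta\to0$. Then \eqref{ll2} holds at $\eta':=\eta^{a/a'}$. Since $\im G_{oo}(E+\ii\eta)/\eta$ is decreasing in $\eta$, we have
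\[
\im G_{oo}(E+\ii\eta)\geq\frac\eta{\eta'}\im G_{oo}(E+\ii\eta')\,.
\]
Therefore $\P(K_{oo}\geq\kappa)\to1$ at $z=z_\sigma$, where $\kappa:=\eta^{1-a/a'+c}$ and $c>0$ is arbitrary. For small $c$ we have $r_\rho/(\eta\kappa)\leq\eta^{(1+a)/a'-2-c}\to0$. Lemma \ref{lem:dec} and Proposition \ref{prop:main} give \eqref{ll3}, so that $a'$ is attainable. After finitely many steps we reach $1/(1+\eps)$.

\emph{Case (ii).} Let $\zeta_0:=z_0$, and let $\zeta_{j+1}$ be the next exit point of the Brownian motion from the disc of radius $\frac12\im\zeta_j$ around $\zeta_j$. Let $J$ be the first index with $\im\zeta_J\leq\eta$. Since $\E[1/\im\zeta_{j+1}\mid\zeta_j]=\frac2{\sqrt3}/\im\zeta_j$, optional stopping gives
\begin{equation}\label{visits}
\E\Bigl[\sum_{j\leq J}\frac1{\im\zeta_j}\Bigm|z_0\Bigr]\leq\frac C\eta\,.
\end{equation}
Let $u$ be uniform on $[1/8,1/4]$, and set
\[
\Phi(\zeta):=\frac1N\sum_x\Bigl(\frac{|G_{xx}(\zeta)-m(z_0)|}{\im m(z_0)}\wedge1\Bigr)\,.
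\]
Let $j_*$ be the first index with $\Phi(\zeta_j)>u$ or $j=J$, and put $z:=\zeta_{j_*}$.

Define $z^U$ in the same way, after setting the rows and columns in $U$ to zero. This changes $G(\zeta)$ by at most $4|U|/\im\zeta$ in trace norm, and hence $\Phi(\zeta)$ by at most $4|U|/(N\im\zeta\im m(z_0))$. By the randomness of $u$, the bound \eqref{visits}, and $\E[1/\im m(z_0)]\leq C$, we get $\P(z\neq z^U)\leq C|U|/(N\eta)$. So $z$ is admissible.

By Lemma \ref{lem:global}, $j_*\geq1$ with probability $1-o(1)$. In that case, at $\zeta_{j_*-1}$ at least half of the vertices satisfy $\im G_{xx}\geq\im m(z_0)/2$. By Harnack's inequality, at $z$ the set $\cal G:=\{x:K_{xx}\geq\im m(z_0)/6\}$ has at least $N/2$ elements. Put $\kappa:=(N\eta)^{-1/2}$. The spectral gap of $S$ gives, for any fixed $j$,
\[
\tfrac12\P(K_{oo}<\kappa)\leq\P(K_{oo}<\kappa,\ x_j\in\cal G)+\rho^j+o(1)\,.
\]
The probability on the right tends to zero by Lemma \ref{lem:harnack}. Hence $\P(K_{oo}<\kappa)\to0$, and Lemma \ref{lem:dec} and Proposition \ref{prop:main} apply.

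It follows that $\Phi(z)\to0$ in probability, so that $z=\zeta_J$ with probability $1-o(1)$. Thus $\E(\im m-\im G_{oo})_+(\zeta_J)\to0$. This function is bounded and subharmonic, and the time $\sigma$ precedes the time of $\zeta_J$. This yields \eqref{ll3}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cube}, \ref{thm:exp}, and \ref{thm:group}]
Fix $x$, and consider the eigenvalues $\lambda_i$ with $u_i(x)^2>4\eta$. On the union of the intervals $[\lambda_i-\eta,\lambda_i+\eta]$ we have $\im G_{xx}(E+\ii\eta)\geq2\geq2\im m$. The integral of $\im G_{xx}$ over this union is at least $\frac\pi2\sum_iu_i(x)^2\ind{u_i(x)^2>4\eta}$. As in \cite{BCHHK}, we conclude that $\E\, h(4\eta)$ is at most $4/\pi$ times the left-hand side of \eqref{ll}.

Theorem \ref{thm:exp} now follows from case (ii) of Theorem \ref{thm:ll}.

For the hypercube, $S$ has the eigenvalues $1-2j/n$ with multiplicities $\binom nj$. Hence $r_\rho\leq2N^{-1+\eps/4}$ for $\rho$ close to $1$. Theorem \ref{thm:cube} follows from case (i), with $\eps/2$ in place of $\eps$ and $\eta=N^{-1+\eps}/4$.

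In Theorem \ref{thm:group} we have $r_\rho=0$, so that \eqref{ll} holds for all $\eta$. We let $\eta\downarrow0$ and use Fatou's lemma. The last claim follows from the ergodicity of Bernoulli percolation.
\end{proof}

\section{Identification of the Green function}\label{sec:diag}

From now on $z$ is decorrelating. For $0<\theta\leq1/100$ we define
\[
t_M(x):=\min\Bigl\{\sum_{y\notin B}S_{xy}\dist(a_y,\cal V)^2:\dim\cal V\leq M,\ S(x,B)\leq\theta\Bigr\}\,.
\]
This quantity is nonincreasing in $M$. It is positive for small $\delta$, because the $a_y$ are linearly independent. Our key estimate is that it decays more slowly than any power of $M$.

\begin{proposition}\label{prop:tail}
For any $\theta$ and $\gamma>0$, and all large enough $M$, we have $\P(t_M(o)<M^{-\gamma}K_{oo})\leq\gamma+o(1)$.
\end{proposition}

The proof is deferred to Section \ref{sec:transport}. In this section we deduce Proposition \ref{prop:main}.

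We use the vectors $\xi_w$ from \eqref{schur} with $U=\emptyset$. Let $\Pi$ be either the identity or the projection onto the orthogonal complement of the $\xi_{w'}$, $w'\in W\setminus\{w\}$. By \eqref{schur2}, $\Pi a_y^W-a_y\in\Span a_W$. Hence Lemma \ref{lem:dual} applies conditionally to $\Pi\xi_w$, with
\begin{equation}\label{tt}
t\geq t_{\ell+|W|}(w)\,.
\end{equation}

\subsection{Off-diagonal entries}
\begin{lemma}\label{lem:off}
If $w$ and $w'$ are two children of $o$ in a sample, then $G_{ww'}\to0$ in probability.
\end{lemma}

\begin{proof}
Let $W$ consist of $n$ children of $o$, and put $\ell:=n^{100}$. Let $\zeta_w$ be the dual vector of $\xi_w$. The pairs $(\xi_w,\zeta_w)$ are conditionally independent. By Lemmas \ref{lem:z}, \ref{lem:dual}, and \ref{lem:harnack}, the following hold up to probability $1/n$, for all distinct $w,w'\in W$.
\begin{itemize}
\item The entries of $G_W$ and $G_W^{-1}$ are at most $n^3$, and $\norm{a_w}\leq n^6\norm{a_o}$. Hence $\norm{\xi_w}\leq n^{10}\norm{a_o}$.
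\item The conclusion of Lemma \ref{lem:dual} holds for $\zeta_w$.
\item $|\scal{\zeta_w}{\xi_{w'}}|\leq n^{-25}\norm{\xi_{w'}}$ and $|\scal{\zeta_w}{\zeta_{w'}}|\leq2n^{-25}$.
\end{itemize}
For $x\in W$, we pair $a_x=-\sum_{w'}G_{w'x}\xi_{w'}$ with $\zeta_w$. By \eqref{tt} this gives
\[
|G_{wx}|\sqrt{t_{2\ell}(w)}\leq|\scal{\zeta_w}{a_x}|+Cn^{-11}\norm{a_o}\,.
\]
The Gram matrix of the $\zeta_w$ has norm at most $2$. Therefore
\[
\sum_{w\in W}|G_{wx}|^2\,t_{2\ell}(w)\leq4K_{xx}+K_{oo}\,.
\]
By exchangeability and Lemma \ref{lem:harnack}, $|G_{wx}|^2t_{2\ell}(w)\leq n^{-3/4}K_{oo}$ for given $w\neq x$, with probability tending to one as $n\to\infty$. By Proposition \ref{prop:tail} and stationarity, the same is true of the event $t_{2\ell}(w)\geq n^{-1/2}K_{oo}$. Hence $|G_{wx}|\leq n^{-1/8}$ with probability tending to one as $n\to\infty$. The law of $G_{wx}$ does not depend on $n$, and the claim follows.
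\end{proof}

\subsection{Diagonal entries}
\begin{lemma}\label{lem:mod}
If $w$ is a child of $o$, then $|G_{oo}G_{ww}|\to1$ in probability.
\end{lemma}

\begin{proof}
Fix a small $\theta$ and put $\Lambda:=\lceil3\theta^{-3}\rceil$.

\emph{Step 1: choice of a scale.} Let $M_i:=\Lambda^iM_0$, where $M_0$ is large depending on $\theta$. By Proposition \ref{prop:tail} and Lemma \ref{lem:harnack}, for any $\gamma>0$ and large $J$ we have $t_0(o)\leq M_J^{2\gamma}t_{M_J}(o)$ with probability at least $1-2\gamma-o(1)$. On this event, at most $4\gamma J\log\Lambda/\theta$ indices $i<J$ satisfy $t_{M_{i+1}}(o)<(1-\theta)t_{M_i}(o)$. Choosing $\gamma$ small, we find $M\geq M_0$, ranging in a fixed finite set, such that
\begin{equation}\label{flat}
\P\bigl(t_{\Lambda M}(o)<(1-\theta)t_M(o)\bigr)\leq\theta+o(1)\,.
\end{equation}

\emph{Step 2: a recursive inequality.} Let $(\cal V,B)$ attain $t_M(o)$, and define
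\[
B':=\{y:\dist(a_y,\cal V)^2<(1-4\theta)|G_{yy}|^2\,t_{\Lambda M}(y)\}\,.
\]
We claim that $\P(w\in B')\leq2\theta^2+o(1)$. Let $W$ consist of $n:=\lceil M\theta^{-3}\rceil$ children of $o$, and put $\hat\xi_w:=\xi_w/\sqrt{t_{\Lambda M}(w)}$. By Lemma \ref{lem:dual} with $\ell=n$ and by \eqref{tt}, each $w\in W$ satisfies
\begin{equation}\label{far}
\dist\bigl(\hat\xi_w,\Span\{\xi_{w'}:w'\neq w\}\bigr)^2\geq1-\theta
\end{equation}
with probability at least $1-\theta^2-o(1)$. Let $I$ be the set of $w\in W\cap B'$ satisfying \eqref{far}.

By \eqref{schur2} and Lemma \ref{lem:off}, $\norm{a_w+G_{ww}\xi_w}/\norm{a_o}\to0$ in probability. The ratio $K_{oo}/(|G_{ww}|^2t_{\Lambda M}(w))$ is tight, by Proposition \ref{prop:tail}. So with probability $1-o(1)$ we have $\dist(\hat\xi_w,\cal V)^2\leq1-3\theta$ for all $w\in I$.

Let $\Gamma$ be the Gram matrix of $(\hat\xi_w)_{w\in I}$, and suppose that $|I|>M$. Its $|I|-M$ smallest eigenvalues then sum to at most $(1-3\theta)|I|$. On the other hand, $\tr\Gamma^{-1}\leq|I|/(1-\theta)$ by \eqref{far}. The Cauchy--Schwarz inequality yields
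\[
(|I|-M)^2\leq\frac{1-3\theta}{1-\theta}|I|^2\leq(1-\theta)^2|I|^2\,.
\]
In all cases, therefore, $|I|\leq M/\theta\leq\theta^2n$, and the claim follows.

By the definition of $B'$,
\begin{equation}\label{rec}
t_M(o)\geq(1-4\theta)\sum_{y\notin B\cup B'}S_{oy}|G_{yy}|^2\,t_{\Lambda M}(y)\,.
\end{equation}

\emph{Step 3: equality in Jensen's inequality.} Put $Y:=\log|G_{ww}|^2$ and $Z:=\log(t_M(w)/t_M(o))$. By \eqref{flat} and \eqref{rec}, there is an event $\cal E$ of probability at least $1-3\theta-o(1)$ such that $\E[\ind{\cal E}\,\ee^{Y+Z}]\leq1+C\theta$. We now let $\theta\to0$ sufficiently slowly along the sequence.

By stationarity $Z$ is symmetric. It is tight from above, and hence tight. Consider any subsequential limit $(Y,Z)$ in law. It satisfies $\E\,\ee^{Y+Z}\leq1$, and $\E Y=0$ by Lemma \ref{lem:z}. Since $Z_+\leq\ee^{Y+Z}+|Y|$, the symmetric variable $Z$ is integrable, and $\E Z=0$. Thus Jensen's inequality is an equality, and $Y+Z=0$.

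We have shown that $\log|G_{ww}|^2+Z\to0$ in probability. Reversing the edge gives $\log|G_{oo}|^2-Z\to0$. The claim follows by adding these two statements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
All limits are in probability. Write $f_x:=f_x^\emptyset$, let $w$ be a child of $o$, and put $F:=f_o+f_w$. Since $|m(z)|\to1$, Lemma \ref{lem:mod} gives $\re F\to0$. By Lemma \ref{lem:z}(ii), $\E(\re F)^2-\E(\im F)^2\to0$. Hence $F\to0$. In particular $K_{ww}-\kappa\to0$, where $\kappa:=\im(m^2/G_{oo})$ does not depend on $w$.

Choose a set $B_0$ with $S(o,B_0)\to0$ outside of which $K_{yy}-\kappa\to0$ uniformly, and put $\Sigma:=\sum_{y\notin B_0}S_{oy}a_ya_y^*$. By Lemma \ref{lem:off} and bounded convergence,
\[
\tr\Sigma^2=\sum_{y,y'\notin B_0}S_{oy}S_{oy'}K_{yy'}^2\to0\,.
\]
A subspace of fixed dimension therefore captures a vanishing part of $\tr\Sigma$. So $t_{\ell+1}(o)\geq(1-\theta)\kappa-o(1)$ for fixed $\ell$ and $\theta$.

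Now apply Lemma \ref{lem:dual} and \eqref{tt} with $W=\{o\}$, recalling that $K_{oo}=|G_{oo}|^2\norm{\xi_o}^2$. Since $\ell$ and $\theta$ are arbitrary, we get
\[
K_{oo}/|G_{oo}|^2\geq K_{ww}-o(1)\,.
\]
With $\phi_x:=\arg G_{xx}\in(0,\pi)$ and Lemma \ref{lem:mod}, this reads $\sin\phi_o\geq\sin\phi_w-o(1)$. The reverse inequality holds by stationarity. Hence
\[
2\cos\frac{\phi_o+\phi_w}2\,\sin\frac{\phi_o-\phi_w}2=\sin\phi_o-\sin\phi_w\to0\,.
\]
Since $\im F\to0$, the cosine equals $\cos\arg m(z)+o(1)=-E_0/2+o(1)$. Therefore $\phi_o-\phi_w\to0$, and so $\im f_o\to0$. Finally, $\E f_o^2\to0$ gives $\re f_o\to0$.
\end{proof}

\section{Transport of determinants}\label{sec:transport}

In this section we prove Proposition \ref{prop:tail}. Throughout, $M$ is large and $k:=\lceil C_0\log M\rceil$, where $C_0\geq1$ is chosen so that $\rho^k\leq M^{-300}$. To lighten the notation, we divide all vectors by $\norm{a_o}$. This does not affect the use of Lemmas \ref{lem:anti} and \ref{lem:ent}, whose conclusions are invariant under scaling.

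Consider a sample of depth $k$ with at most $M^2$ nodes. A \emph{family} consists of a child of $o$ and all its descendants. By Lemmas \ref{lem:z} and \ref{lem:harnack} and by \eqref{dec}, the following \emph{crude bounds} hold up to probability $1/M$.
\begin{enumerate}[label=(C\arabic*)]
\item The norms $\norm{a_x}$ at adjacent nodes differ by a factor of at most $M^9$. Hence $M^{-9k}\leq\norm{a_x}\leq M^{9k}$ at all nodes.
\item For $M^2$ prescribed pairs $(U,W)$ of sets of nodes, all entries of $G^{(U)}$ between nodes, and all entries of $(G_W^{(U)})^{-1}$, are at most $M^7$ in absolute value.
\item If $v$ has depth $k$ and $x$ lies in another family, then $|\scal{a_v}{a_x}|\leq M^{-100}\norm{a_v}\norm{a_x}$.
\end{enumerate}
We always prescribe in (C2) the pairs that occur in the argument at hand. The bound (C3) also holds for samples with $M^3$ nodes.

Both arguments below remove one node at a time. If $U$ has been removed and $Z\cup\{w\}$ is a set of further nodes, then \eqref{schur} with $W=\{w\}$ gives
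\begin{equation}\label{step}
(a_w^U,\,a_Z^U)=(\xi_w,\,a_Z^{U\cup\{w\}})\,T\,.
\end{equation}
Here $T$ differs from the identity only in the row of $w$, whose entries are $-G^{(U)}_{wx}$. Thus $\det T=-G^{(U)}_{ww}$, and $\norm T+\norm{T^{-1}}\leq M^C$ under (C2).

\subsection{A rough lower bound}
We first run the argument without branching, allowing large losses.

\begin{lemma}\label{lem:weak}
Up to probability $1/M$, every subspace $\cal V$ with $\dim\cal V\leq M^{4/5}$ satisfies
\[
S\bigl(o,\{y:\dist(a_y,\cal V)\geq\ee^{-(\log M)^4}\norm{a_o}\}\bigr)\geq M^{-1/5}\,.
\]
\end{lemma}

\begin{proof}
Take $M$ independent walks of length $k$ from $o$, and let $W_j$ be the set of their $j$th nodes. Put $U_j:=W_1\cup\dots\cup W_{j-1}$, $\cal A_j:=a_{W_j}^{U_j}$, and $n:=\lfloor M/k\rfloor$. For a tuple $\cal A$ of $M$ vectors, let $\Delta(\cal A)$ be the Hilbert--Schmidt norm of its $n$th exterior power. Thus $\Delta(\cal A)^2$ is the $n$th elementary symmetric function of the $s_i(\cal A)^2$. All statements below hold up to probability $1/M$.

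We pass from $\cal A_j$ to $\cal A_{j+1}$ by treating the nodes $w\in W_j$ one at a time. First we apply \eqref{step}. At most one singular value of $T^{-1}$ exceeds $1$, so this increases $\Delta$ by a factor of at most $M^C$. Then we replace $\xi_w$ with $a_{w'}^{U\cup\{w\}}$, where $w'$ is the child of $w$. As a function of this one vector, $\Delta^2$ is a nonnegative constant plus the squared norm of a linear map. Neither depends on the row of $w$ or on $w'$. By Lemma \ref{lem:anti}, the replacement increases $\Delta$ by a factor of at most $M^5$, up to probability $M^{-3}$. Altogether,
\begin{equation}\label{w1}
\Delta(\cal A_j)\leq M^{CkM}\Delta(\cal A_1)\qquad(1\leq j\leq k)\,.
\end{equation}

Iterating \eqref{schur2} gives $a_{W_k}=\sum_{j=1}^k\cal A_jT_j$ with $\norm{T_j}\leq M^C$. By (C1) and (C3), $s_{\min}(a_{W_k})\geq M^{-Ck}$. Since $k(n-1)+1\leq M$, Weyl's inequality shows that $s_n(\cal A_j)\geq M^{-Ck}$ for some $j$. By \eqref{w1}, $\Delta(\cal A_1)\geq M^{-Ck^2n}$. Moreover, $\Delta(\cal A_1)\leq2^Ms_1(\cal A_1)\cdots s_n(\cal A_1)$ and $s_1(\cal A_1)\leq M^{10}$. We conclude that
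\begin{equation}\label{w2}
s_{\lceil n/2\rceil}(\cal A_1)\geq M^{-Ck^2}\geq\ee^{-C(\log M)^3}\,.
\end{equation}

Now suppose that $(H,z,o)$ violates the claim for some $\cal V$. With conditional probability at least $1/2$, all but $2M^{4/5}$ columns of $\cal A_1=a_{W_1}$ lie within $\ee^{-(\log M)^4}$ of $\cal V$. Then $\cal A_1$ is within $\sqrt M\,\ee^{-(\log M)^4}$ of an operator of rank at most $3M^{4/5}$, which contradicts \eqref{w2}. So the claim fails with at most twice the probability that \eqref{w2} fails.
\end{proof}

\begin{lemma}\label{lem:strong}
Let $\ell$ be large, and let $Z$ be a set of at most $\ell$ nodes of a sample. Up to probability $1/\ell$,
\[
s_{\min}(a_Z)\geq\ee^{-(\log\ell)^5}\min_{x\in Z}\norm{a_x}\,.
\]
\end{lemma}

\begin{proof}
Use \eqref{schur} with $U=\emptyset$ and $W=Z$, and put $M:=\ell^{10}$. For $x\in Z$, let $\Pi$ project onto the orthogonal complement of the $\xi_{x'}$, $x'\neq x$. By \eqref{schur2}, $\norm{\Pi a_y^Z}\geq\dist(a_y,\Span a_Z)$.

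By stationarity, Lemma \ref{lem:weak} holds at $x$. On that event, the vectors $b_y=\Pi a_y^Z$ satisfy $q_\theta\geq\ee^{-(\log M)^4}\norm{a_x}$ with $\theta=M^{-1/5}$. Lemma \ref{lem:anti} gives $\norm{\Pi\xi_x}\geq q_\theta/M$ up to probability $M^{-9/10}$.

The smallest singular value of $\xi_Z$ is at least $\ell^{-1/2}$ times the smallest distance from one of its columns to the span of the others. Finally, $s_{\min}(a_Z)\geq s_{\min}(\xi_Z)/\norm{G_Z^{-1}}$, and $\norm{G_Z^{-1}}\leq\ell^4$ up to probability $1/\ell$.
\end{proof}

\subsection{The sharp lower bound}
\begin{proposition}\label{prop:det}
Let $\eps>0$, let $M$ be large, and let $W_1$ consist of $M$ children of $o$. There is an event $\Omega$ with $\P(\Omega^c)\leq M^{-1/2}+o(1)$, on which (C1) holds, such that
\[
\E\bigl[\ind\Omega\log\det(K_{W_1}/K_{oo})\bigr]\geq-\eps kM-o(1)\,.
\]
\end{proposition}

\begin{proof}
Fix $L$ large depending on $\eps$, and put $R:=k^6$ and $\ell:=k^{100}$.

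\emph{Step 1: the branching walk.} The nodes of $W_1$ are \emph{active}. Each active node $w$ of depth $j<k$ receives $L$ children and an independent Bernoulli variable $\chi_w$ of mean $1/L$. Its children are active if and only if $\chi_w=1$. Let $W_j$ be the set of active nodes of depth $j$. Then $\E|W_j|=M$ and $\E|W_j|^2\leq2M^2$. Call the resulting sample $\cal T$. We always condition on its shape when applying the earlier lemmas.

For each $y\in W_k$ we add $\ell-1$ further children of the parent of $y$. Together with $y$ they form a set $Z_y$.

Let $\Omega$ be the event that $\cal T$ has at most $M^2$ nodes, that (C1) and (C2) hold on $\cal T$, that (C3) holds on the enlarged sample, and that the bound of Lemma \ref{lem:strong}, with $M^2$ in place of $\ell$, holds for the nodes of $\cal T$. Then $\P(\Omega^c)\leq M^{-1/2}+o(1)$.

For disjoint sets $U,Z\subset\cal T$ we have $s_{\min}(a_Z^U)\geq s_{\min}(a_{\cal T})$, by \eqref{schur2}. Hence, on $\Omega$, all tuples appearing in Step 2, including both tuples in \eqref{step}, have their singular values in $[\ee^{-R/4},\ee^{R/4}]$.

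\emph{Step 2: telescoping.} We remove the active nodes of depth less than $k$ one at a time, in order of depth. At each stage, $U$ is the set of removed nodes. The \emph{current tuple} consists of the vectors $a_x^U$, where $x\notin U$ is active and either lies in $W_1$ or has its parent in $U$. Let $F$ be the logarithm of its Gram determinant. Initially, $F_{\rm in}=\log\det(K_{W_1}/K_{oo})$. At the end, $F_{\rm fin}=\log\det\Gram(a_{W_k}^U)$ with $U=W_1\cup\dots\cup W_{k-1}$.

Consider the removal of $w$, when the current nodes are $Z\cup\{w\}$. Let $\Pi$ project onto the orthogonal complement of $a_Z^{U\cup\{w\}}$, and let $w_1,\dots,w_L$ be the children of $w$. Define
\[
Y_w:=\log|G^{(U)}_{ww}|^2\,,\qquad X_w:=\log\norm{\Pi\xi_w}^2\,,\qquad X_w':=\frac1L\log\det\Gram\bigl(\Pi a_{w_i}^{U\cup\{w\}}\bigr)_{i=1}^L\,.
\]
By \eqref{step}, $F$ decreases by $Y_w+X_w-L\chi_wX'_w$. On $\Omega$ we have $|X_w|,|X_w'|\leq R/2$, and therefore
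\begin{equation}\label{tele}
F_{\rm in}-F_{\rm fin}=\sum_w\Bigl(Y_w+[X_w-X'_w]_R+(1-L\chi_w)[X'_w]_R\Bigr)\,.
\end{equation}

We take the expectation of the right-hand side on the whole probability space. The expected number of terms is $(k-1)M$.
\begin{itemize}
\item The first summand has mean $o(1)$, by Lemma \ref{lem:z}(ii).
\item The second has mean at least $-C(\log L/L+\ee^{-R})-o(1)$. This is Lemma \ref{lem:ent}, applied conditionally on $H^{(U\cup\{w\})}$, $z$, and the earlier nodes. The vectors $\Pi a_y^{U\cup\{w\}}$ have real inner products because the $a_y^{U\cup\{w\}}$ do, and $\Pi\xi_w\neq0$ because of its component along $\mathbf 1_w$.
\item The third has mean zero, because $\chi_w$ is independent of $X'_w$ and of the earlier choices.
\end{itemize}
The right-hand side of \eqref{tele} has $L^2$-norm at most $CLRkM$. Its contribution from $\Omega^c$ is thus at most $CLRkM^{3/4}+o(1)$. For large $L$ and $M$ we obtain
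\begin{equation}\label{tele2}
\E[\ind\Omega(F_{\rm in}-F_{\rm fin})]\geq-\eps kM/2-o(1)\,.
\end{equation}

\emph{Step 3: the last generation.} Put $\beta:=\ee^{k^{3/4}}$. Call an active node $x$ \emph{heavy} if $\norm{a_x}>\beta$. For $y\in W_k$, let $n_y$ be the number of active nodes in its family. Call $y$ \emph{regular} if $n_y\leq\ell$ and the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\max_{v\in Z_y}\norm{a_v}\leq\beta$ and $s_{\min}(a_{Z_y})\geq2/\beta$.
\item There is a unit vector $\zeta_y\in\Span a_{Z_y}$ with $|\scal{\zeta_y}{a_y}|\geq1/\beta$ that is orthogonal to $a_x$ for all other active nodes $x$ of the family of $y$.
\end{enumerate}
We apply Lemma \ref{lem:harnack}(ii) with $u=k^{2/3}$ and large $\nu$, together with Lemma \ref{lem:strong}. They show that, up to probability $1/\ell$, a given node is not heavy and a given $y$ satisfies (a).

To check (b), let $Q$ project onto the subspace of $\Span a_{Z_y}$ orthogonal to the vectors $a_x$ in question. Its codimension is at most $n_y$. Under (a), the Gram matrix of $(Qa_v)_{v\in Z_y}$ therefore dominates $4/\beta^2$ times a projection of corank at most $n_y$. So $\norm{Qa_v}\geq1/\beta$ for all but $2n_y$ elements $v\in Z_y$. Both $Q$ and (a) are symmetric in the nodes of $Z_y$, and these nodes are exchangeable given all others. Hence the probability that (a) holds and (b) fails is at most $2n_y/\ell$.

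For the critical branching process we have $\E\sum_{y\in W_k}n_y\leq Mk(1+kL)$. Let $\cal N$ be the number of heavy nodes plus the number of irregular nodes of $W_k$. The above estimates give
\begin{equation}\label{bad}
\E\,\cal N\leq Mk^{-90}+o(1)\,.
\end{equation}

We now work on $\Omega$. Let $y$ be regular. By (a), (b), and (C3), we have $|\scal{\zeta_y}{a_x}|\leq M^{-99}$ for every active $x\neq y$ that is not heavy. Likewise $|\scal{\zeta_y}{\zeta_{y'}}|\leq M^{-99}$ for regular $y'$ in another family. In particular, the Gram matrix of the $\zeta_y$ has norm at most $\ell+1$.

By \eqref{schur2} and (C2), $a_{y'}^U=a_{y'}-\sum_{x\in U}c_{xy'}a_x$ with $|c_{xy'}|\leq M^{16}$. Consider the matrix $(\scal{\zeta_y}{a_{y'}^U})$ indexed by the regular nodes. It is the sum of three matrices: a diagonal one with entries of modulus at least $1/\beta$, one of norm at most $M^{-70}$, and one whose rank is at most the number of heavy nodes.

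It follows that all but $\cal N$ singular values of $a^U_{W_k}$ are at least $\beta^{-2}$. The remaining ones are at least $\ee^{-R/4}$. Thus $F_{\rm fin}\geq-4k^{3/4}|W_k|-R\,\cal N$ on $\Omega$. By \eqref{bad},
\[
\E[\ind\Omega F_{\rm fin}]\geq-5k^{3/4}M-o(1)\,.
\]
Together with \eqref{tele2}, this concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
Let $\cal N_-$ be the number of eigenvalues of $K_{W_1}/K_{oo}$ below $M^{-\gamma}$. By Hadamard's inequality,
\[
\log\det(K_{W_1}/K_{oo})\leq\sum_{w\in W_1}\log(1+K_{ww}/K_{oo})-\gamma\,\cal N_-\log M\,.
\]
By (C1) and Lemma \ref{lem:harnack}(i), the sum has expectation at most $CM+o(1)$ on $\Omega$. Proposition \ref{prop:det} gives
\[
\E[\ind\Omega\,\cal N_-]\leq\frac{(\eps k+C)M}{\gamma\log M}+o(1)\,.
\]
Since $k\asymp\log M$, for small $\eps$ and large $M$ we get $\P(\cal N_-\geq M/2)\leq\gamma/2+o(1)$.

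Suppose that $t_{\lfloor M/10\rfloor}(o)<M^{-\gamma}K_{oo}/40$, with minimizer $(\cal V,B)$. By Markov's inequality, with conditional probability at least $1/2$, at most $M/10$ nodes of $W_1$ lie in $B$, and the others satisfy $\sum_w\dist(a_w,\cal V)^2<M^{1-\gamma}K_{oo}/4$. In that case at most $M/10+M/10+M/4$ eigenvalues are at least $M^{-\gamma}$, so that $\cal N_-\geq M/2$. Hence
\[
\P\bigl(t_{\lfloor M/10\rfloor}(o)<M^{-\gamma}K_{oo}/40\bigr)\leq\gamma+o(1)\,.
\]
The claim follows after renaming $M$ and $\gamma$.
\end{proof}

\appendix
\section{Appendices}\label{app}

\subsection{Proof of Lemmas \ref{lem:global} and \ref{lem:z}}
\begin{proof}[Proof of Lemma \ref{lem:global}]
Let $h$ be the row of $x$, and put $G':=G^{(U\cup\{x\})}$. Schur's complement formula gives $G^{(U)}_{xx}-m=G^{(U)}_{xx}\,m\,(h^\top G'h-m)$. A variance computation, using Definition \ref{def:ens} and $\norm{G'}\leq1/\im\zeta$, gives
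\[
\E\Bigl|h^\top G'h-\sum_yS_{xy}G'_{yy}\Bigr|\leq\frac{C\delta}{\im\zeta}\,.
\]
Let $\Delta_j$ be the upper limit of $\sup_{|U|\leq j,\,x\notin U}\E|G^{(U)}_{xx}-m|$. Then $\Delta_j\leq(\im\zeta)^{-2}\Delta_{j+1}$ and $\Delta_j\leq2/\im\zeta$. So $\Delta_j=0$ for $\im\zeta>1$. The general case follows from Montel's theorem and analytic continuation.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:z}]
Let $g$ be the Stieltjes transform of a positive measure of mass $\mu$, which may depend on $H$. We have $\int\im g(E+\ii\alpha)\,\dd E=\pi\mu$. The weak-type inequality \cite{Loo} states that $|\{E:|g(E+\ii\alpha)|>u\}|\leq C\mu/u$.

Let $\varphi(\zeta)$ be the harmonic measure of $\R\setminus[-u,u]$ seen from $\zeta$. Then
\[
\tfrac12\ind{|\zeta|\geq u}\leq\varphi(\zeta)\leq C\im\zeta/u+\ind{|\zeta|>u/2}\,.
\]
By optional stopping, $\P(|g(z)|\geq u)\leq2\,\E\varphi(g(z_0))\leq C\,\E\mu/u$. Similarly, $\P(|z|\geq u)\leq C/u$. Part (i) now follows by polarization, using
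\[
(G_W^{(U)})^{-1}=H_W-z-H_{W\cdot}\,G^{(U\cup W)}H_{\cdot W}
\]
and the fact that each row of $H$ has expected squared norm at most $2$.

The tail bound in (ii) follows from (i). Given $H$ and the sample, $F$ is bounded and analytic on $\{\im\zeta\geq\eta/2\}$. Hence $F(z_0)$ is a conditional expectation of $F(z)$. It is therefore uniformly integrable, and it tends to zero in probability by the choice of $\alpha$. The last claim follows since $\E\log|m(z)|\to0$.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:anti}, \ref{lem:ent}, and \ref{lem:dual}}
In the first two proofs we regard the Hilbert space as real and finite-dimensional.

\begin{proof}[Proof of Lemma \ref{lem:anti}]
We use Esseen's inequality \cite{Ess}. It states that independent real variables $X_y$, with symmetrizations $\tilde X_y$, satisfy
\[
\sup_a\P\Bigl(\Bigl|\sum_yX_y-a\Bigr|\leq\lambda\Bigr)\leq C\lambda\Bigl(\sum_y\E[\tilde X_y^2\wedge\lambda^2]\Bigr)^{-1/2}\,.
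\]
We may assume that $q_\theta=1$ and $\lambda\geq\delta$. Let $g$ be an independent standard Gaussian vector. Call $g$ good if $s(\{y:|\scal g{b_y}|\geq1/10\})\geq\theta/2$. By Markov's inequality, $g$ is good with probability at least $0.84$. If $\norm\xi\leq\lambda$, then $|\scal g\xi|\leq\lambda$ with conditional probability at least $0.68$. Hence
\[
\P(\norm\xi\leq\lambda)\leq2\sup_{g\text{ good}}\P(|\scal g\xi|\leq\lambda)\,.
\]
For good $g$ and $X_y=h_y\scal g{b_y}$, the sum in Esseen's inequality is at least $\theta/100$, because $|\tilde h_y|\leq2\delta$. This proves the first bound.

The second probability is at most $\theta+\P(\norm\xi<q_\theta/u)$. We conclude by choosing $\theta=(1/u+\delta)^{2/3}\wedge1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ent}]
Let $\theta:=1/(2RL^2)$ and $q:=q_\theta$. Call $y$ \emph{light} if $\norm{b_y}\leq q$, and put
\[
\Sigma:=\sum_{y\text{ light}}s_yb_yb_y^\top\,,\qquad\sigma^2:=\tr\Sigma\,.
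\]
Let $\cal L$ be the event that $y_1,\dots,y_L$ are light. Its complement has probability at most $L\theta$, so it affects the expectation by at most $1/L$. If $\sigma=0$, then $X'=-\infty$ on $\cal L$ and we are done. We assume $\sigma>0$.

Let $g,g_1,\dots,g_L$ be independent centred Gaussian vectors with covariance $\Sigma$. Let $e_L$ be the $L$th elementary symmetric function of the eigenvalues $\lambda_i$ of $\Sigma$. By the Cauchy--Binet formula,
\[
\det\Gram(g_1,\dots,g_L)=\sum_{|I|=L}\Bigl(\prod_{i\in I}\lambda_i\Bigr)(\det\Gamma_I)^2\,,
\]
where each $\Gamma_I$ is an $L\times L$ standard Gaussian matrix. We have $\E\log(\det\Gamma_I)^2=\sum_{j=1}^L\E\log\chi_j^2$ and $\E\log\chi^2_j\geq\log j-2/j$. Hadamard's inequality and Jensen's inequality therefore give
\[
L\,\E\log\norm g^2\geq\E\log\det\Gram(g_1,\dots,g_L)\geq\log(L!\,e_L)-L\eps_L\,,\qquad\eps_L:=\frac{2(1+\log L)}L\,.
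\]
Put $\Delta:=\exp(\E\log\norm g^2+\eps_L)$. By the concavity of the logarithm, $c\sigma^2\leq\Delta\leq C\sigma^2$. Again by the Cauchy--Binet formula, $\E[\ind{\cal L}\,\ee^{LX'}]=L!\,e_L\leq\Delta^L$. Hence $\E[\ind{\cal L}(X'-\log\Delta)_+]\leq1/L$. It remains to prove
\begin{equation}\label{lastent}
\E[X-\log\Delta]_R\geq-\eps_L-C\ee^{-R}-o(1)\,.
\end{equation}

If $\sigma^2\leq\delta q^2$, then Lemma \ref{lem:anti} gives $\norm\xi\geq\delta^{1/4}q\geq\delta^{-1/4}\sigma$ with probability $1-o(1)$, and \eqref{lastent} follows.

Otherwise, we condition on the $h_y$ that are not light, and write $\xi=b'+\sum_{y\text{ light}}(h_y-\E h_y)b_y$. Each summand has norm at most $\sqrt\delta\,\sigma$. For smooth compactly supported $\varphi$, the third derivative of $v\mapsto\varphi(\norm v^2/\sigma^2)$ is at most $C_\varphi\sigma^{-3}$, in any dimension. Lindeberg's replacement method and a uniform approximation of the test function thus allow us to replace $\xi$ with $b'+g$ in \eqref{lastent}, at a cost $o(1)$.

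By Anderson's inequality \cite{And}, $\norm{b'+g}$ stochastically dominates $\norm g$. Finally,
\[
\E[\log(\norm g^2/\Delta)]_R\geq\E\log(\norm g^2/\Delta)-\ee^{-R}\sigma^2/\Delta\geq-\eps_L-C\ee^{-R}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dual}]
Call $y$ light if $\norm{b_y}\leq q:=q_\theta$. Put
\[
\Sigma:=\sum_{y\text{ light}}s_yb_yb_y^*\,,\qquad\xi^\circ:=\sum_{y\text{ light}}(h_y-\E h_y)b_y\,.
\]
Let $\lambda$ be the $\ell$th largest eigenvalue of $\Sigma$. If $\lambda=0$, then $t=0$ and we take $\zeta=0$. Otherwise let $T:=\tr(\Sigma\wedge\lambda)$. Then $T\geq\ell\lambda$. Moreover $T\geq t$, since the indices that are not light have mass less than $\theta$.

If $T\leq\delta q^2$, then $\norm\xi\geq\delta^{-1/4}\sqrt T$ with probability $1-o(1)$, by Lemma \ref{lem:anti}. Again $\zeta=0$ has the required properties.

In the remaining case, set $Q:=(1\wedge\lambda/\Sigma)^{1/2}$ and $\zeta:=Q^2\xi^\circ/\sqrt T$. Since $Q\Sigma Q=\Sigma\wedge\lambda$, we have $\E|\scal\zeta v|^2\leq\norm{Qv}^2/\ell$. The variable $\norm{Q\xi^\circ}^2$ has mean $T$ and variance at most
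\[
2\tr(\Sigma\wedge\lambda)^2+\delta^2q^2T\leq(2/\ell+\delta)T^2\,.
\]
The vector $b':=\xi-\xi^\circ$ is independent of $\xi^\circ$. So, up to probability $\ell^{-1/2}$,
\[
\bigl|\norm{Q\xi^\circ}^2-T\bigr|\leq\ell^{-1/4}T\,,\qquad|\scal\zeta{b'}|\leq\ell^{-1/4}\norm{Qb'}\leq\ell^{-1/4}(\norm\xi+2\sqrt T)\,.
\]
On this event $\norm\zeta\leq1+\ell^{-1/4}$ and $|\scal\zeta\xi|\geq(1-3\ell^{-1/4})\sqrt T-\ell^{-1/4}\norm\xi$. For large $\ell$ this implies $\sqrt T\leq4\norm\xi$, and the claim follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:harnack}}
By \eqref{schur} with $W=\{o\}$,
\[
\frac{\norm{a_{x_1}}}{\norm{a_o}}\leq\frac1{|G_{oo}|}\Bigl(\frac{\norm{a_{x_1}^{\{o\}}}}{\norm{\xi_o}}+|G_{ox_1}|\Bigr)\,.
\]
Lemmas \ref{lem:z} and \ref{lem:anti} give the upper bound in (i). The lower bound follows by stationarity.

For (ii), put $g(x,y):=[\log(\norm{a_y}/\norm{a_x})]_R$ and $\varphi(x):=\sum_yS_{xy}g(x,y)$. By (i), the $L^\nu$-norm of $g(x_0,x_1)$ is at most $C_\nu+o(1)$, where $C_\nu$ does not depend on $R$. Since $g$ is antisymmetric,
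\[
2\sum_{i=1}^jg(x_{i-1},x_i)=\sum_{i=1}^j\bigl(g(x_{i-1},x_i)-\varphi(x_{i-1})\bigr)-\sum_{i=1}^j\bigl(g(x_i,x_{i-1})-\varphi(x_i)\bigr)+\varphi(x_0)-\varphi(x_j)\,.
\]
The first sum on the right is a martingale, and the second has the same law by stationarity. By Burkholder's inequality, the left-hand side has $L^\nu$-norm at most $C_\nu\sqrt j+o(1)$. It equals $2\log(\norm{a_{x_j}}/\norm{a_o})$ up to probability $j\ee^{-R/3}$. We conclude by Markov's inequality, letting $R\to\infty$. \qed

\end{document}
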